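\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\def\e{\varepsilon}
\def\NN{{\cal N}}
\def\FF{{\cal F}}
\def\Re{\mathop{\rm Re}}
\def\hd#1{\medskip\noindent{\sc #1}}
\begin{document}

\noindent Dynamical Systems / {\sl Syst\`emes Dynamiques}.

\begin{center}
{\bf Failure of dynamical localization in a disordered chain of pendulums}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{small}
{\bf Abstract:}
{\it The small oscillations of a chain of weakly coupled random pendulums are
Anderson localized, and all the moments of their energy distribution stay
bounded. We prove that this is false for the nonlinear chain. Almost surely,
there is a motion starting on three sites whose high moments are unbounded.}
\begin{center}
\bf D\'elocalisation dans une cha\^\i ne d\'esordonn\'ee de pendules
\end{center}
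{\bf R\'esum\'e :}
{\it La localisation dynamique d'une cha\^\i ne de pendules al\'eatoires
faiblement coupl\'es ne survit pas \`a la non-lin\'earit\'e. Il existe presque
s\^urement un mouvement, port\'e initialement par trois sites, dont les moments
d'ordre \'elev\'e ne sont pas born\'es.}
\end{small}

\medskip\noindent{\bf Version fran\c caise abr\'eg\'ee}

On consid\`ere la cha\^\i ne (\ref{chain}), \`a couplage petit mais fix\'e. Pour
presque tout d\'esordre, on construit une solution d'\'energie finie dont le
moment d'ordre $p>p_0$ cro\^\i t au moins comme $(\log t)^{p-p_0}$ le long d'une
suite de temps. Un pendule en rotation rapide sert d'horloge, et ses deux voisins
suivent leurs s\'eparatrices. Un recollement de boucles permet de prescrire les
instants o\`u ils font un tour. Ces instants sont choisis de fa\c con \`a
contr\^oler tous les modes d'Anderson des deux demi-cha\^\i nes. On peut alors
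exciter un mode lointain jusqu'\`a une amplitude polynomiale, l'\'eteindre, et
recommencer plus loin.

\begin{center}------\end{center}

Consider the infinite chain of pendulums
\begin{equation}\label{chain}
\ddot q_n+V_n\sin q_n=\e\big(\sin(q_{n+1}-q_n)+\sin(q_{n-1}-q_n)\big),
\qquad n\in{\bf Z},
\end{equation}
where the $V_n$ are independent and uniformly distributed in $[1,2]$. Put
$$E_n=\tfrac12\dot q_n^2+V_n(1-\cos q_n),\qquad M_p(t)=\sum_n|n|^pE_n(t).$$
The linearization at rest is the wave equation of an Anderson operator. It is
dynamically localized: almost surely, each moment of each solution with finitely
supported data is bounded in time \cite{Aiz,AW}.

Whether localization survives a nonlinearity is a question that goes back to
Fr\"ohlich, Spencer and Wayne \cite{FSW}. Numerical experiments show a slow
spreading \cite{PS,FKS}, whose persistence is debated \cite{Rev}. The rigorous
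results are on the side of stability. They provide localized periodic orbits and
invariant tori \cite{FSW,AF,BW}, or upper bounds on the spreading over long times
\cite{BFG,WZ,DHP}. Energy has been carried along lattices of pendulums by Arnold
diffusion in \cite{KLS,GG}, but without disorder, and for couplings designed for
that purpose. To our knowledge, no finitely supported datum with an unbounded
moment was known for a nonlinear chain with i.i.d.\ disorder and localized linear
part. We prove:

\hd{Theorem:}
{\it There are absolute constants $\e_0,p_0>0$ with the following property. For
$0<\e<\e_0$ and almost every $(V_n)$, equation (\ref{chain}) has a solution with
$E_n(0)=0$ outside three consecutive sites, and there are times $t_r\to\infty$
and sites $n_r$ such that
$$n_r\ge\frac{\log t_r}{3|\log\e|},\qquad E_{n_r}(t_r)\ge n_r^{-p_0}.$$
In particular $\limsup_{t\to\infty}M_p(t)/(\log t)^{p-p_0}>0$ for every $p>p_0$.}

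\medskip
The energy of this solution is bounded by an absolute constant, but it is not
small. The solution is a special one and $p_0$ is large. We claim nothing about
typical data or about the second moment.

The starting point is the way in which Bernard \cite{Ber}, after Bessi
\cite{Bes}, treats Arnold's mechanism \cite{Arn}. In a system that is hyperbolic
before it is perturbed, loops along the separatrices can be glued at a
nondegenerate extremum of the Melnikov potential, and each transition takes a
controlled time. We use such a system, made of three sites of the chain, as a
source of pulses whose dates we are free to choose. Steering a slow variable by
the choice of an itinerary is a familiar idea \cite{GT}. The difficulty here is
that each pulse excites infinitely many undamped modes, with dense frequencies,
and all of them must be kept under control forever.

Below, $\e$ is small and fixed, and $C,c$ denote positive absolute constants.

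\hd{1- The unperturbed system:}
We call the site $0$ the {\it clock} and the sites $\pm1$ the {\it engines}. For
$\e=0$ an engine with parameter $V$ has the separatrix
$\gamma^0(t)=4\arctan e^{\sqrt Vt}-\pi$. Let $\Theta^0$ be a positive rotation of
the clock, with $\Theta^0(0)=0$ and period $h$. The Melnikov function
$${\cal A}(s)=\int_{-\infty}^{+\infty}\dot\gamma^0(t)
\sin\big(\Theta^0(t+s)-\gamma^0(t)\big)\,dt$$
vanishes at $0$ by parity. An absolute constant $h_0$ will be fixed in Lemma 3.

\hd{Condition 1:} $c\le h\le h_0$, and $|{\cal A}'(0)|\ge c$ for both engines.

\medskip
Suppose first that $V_{-1}=V_0=V_1=3/2$. Taking $t/h$ as variable of integration,
one sees that
${\cal A}'(0)=\int\dot\gamma^0\dot\Theta^0\cos(\Theta^0-\gamma^0)\,dt$ is an
analytic function of the energy of the rotation. It tends to
$\int(\dot\gamma^0)^2>0$ at the separatrix energy, so its zeros are isolated. We
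fix a large energy that is not a zero. Condition 1 then holds whenever
$V_{-1},V_0,V_1$ lie in a fixed neighbourhood of $3/2$.

The remaining sites form two half-chains. They are treated in the same way, and we
describe the right one. Put $\gamma=q_1$ and $u_x=q_{x+1}$ for $x\ge1$, and
relabel the $V$'s accordingly. Then
$$\ddot u+Hu=\NN(u)+\e\big(\sin(\gamma-u_1)+u_1\big)\delta_1,\qquad
(Hu)_x=V_xu_x+\e(2u_x-u_{x+1}-u_{x-1}),$$
with $u_0=0$. The map $\NN$ is an odd analytic gradient, and
$\NN(u)_x=O(|u_x|^3+\e|u_{x\pm1}|^3)$. The spectrum of $H$ lies in $[1,2+4\e]$. Set
$$\kappa=\e^{0.999},\qquad\lambda=2/\e,\qquad\Lambda=12/\e.$$

\hd{Condition 2:} $H$ has an orthonormal basis of real eigenfunctions,
$H\phi_j=\nu_j^2\phi_j$ with $\nu_j>0$, and
$\sum_j|\phi_j(x)\phi_j(y)|\le Cy^2\kappa^{|x-y|}$ for all $x,y\ge1$.

\medskip
Let $P_x(\nu)$ be the solution of $(H-\nu^2)P=0$ with $P_1=1$. The recursion gives
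$|P_x(\nu)|\le\Lambda^{x-1}$ for complex $|\nu|\le3$, and
$|P_x(\nu_j)|\le\lambda^{x-1}$. Since $\phi_j(x)=\phi_j(1)P_x(\nu_j)$, we may
write $\phi_j(1)=\e^{d_j}$, and order the modes by increasing $d_j$. Then
\begin{equation}\label{count}
j\le4(1+d_j),\qquad\sum_j\phi_j(1)^{0.01}\le C,\qquad d_j\le3j.
\end{equation}
Indeed $|\phi_l(x)|\le C\kappa^{x-1}\e^{-d_l}$, so each of the first $j$ modes has
at least half of its mass in $x\le2d_j+2$. This gives the first two bounds. The
third follows from
$1\le\sum_{l\ge j}\sum_{x\le j}\phi_l(x)^2\le Cj\lambda^{2j-2}\e^{d_j}$.

\hd{Condition 3:} For all large $k$, any three modes with
$d_j,d_{j'},d_l\le30k$ satisfy $|\nu_j+\nu_{j'}-2\nu_l|\ge k^{-15}$, unless
$j=j'=l$.

\medskip
We use two known estimates. First, for each $s<1$ and small $\e$, the spectrum is
almost surely pure point and
${\bf E}\sum_j|\phi_j(x)\phi_j(y)|\le C_s(C_s\e^s)^{|x-y|}$; see \cite{Aiz} and
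\cite[Ch.~6--7]{AW}. By Markov's inequality, with $s=0.9995$, Condition 2 has
probability at least $1/2$. Second, the restriction of $H$ to $[1,m]$ has two
eigenvalues in a given interval of length $\eta$ with probability at most
$C(m\eta)^2$ \cite{Min}. Hence its eigenvalues are $m^{-4}$-separated, except with
probability $Cm^{-2}$.

Adding a constant $s$ to $V_1,\dots,V_m$ preserves this separation. Take three
frequencies of the box, with $j\ne j'$, and let $g=\nu_j+\nu_{j'}-2\nu_l$. Then
$$\frac{dg}{ds}=\frac{(\nu_j-\nu_{j'})^2}{2\nu_j\nu_{j'}(\nu_j+\nu_{j'})}+O(|g|),$$
so $\{s:|g|\le m^{-14}\}$ is an interval of length at most $Cm^{-6}$. There are
$m^3$ triples, and the lines $V+s(1,\dots,1)$ enter the cube through $m$ faces.
The total exceptional probability is therefore $O(m^{-2})$, and the
Borel--Cantelli lemma applies. Now take $m=200k$. Under Condition 2, the modes
with $d_j\le30k$ give almost orthonormal approximate eigenvectors of the box, with
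errors below $\e^{100k}$. Their frequencies are thus exponentially close to
distinct frequencies of the box, and Condition 3 follows.

The three central sites and the two half-chains are independent. So the three
conditions hold, on both sides, with positive probability. By ergodicity they
almost surely hold around some site, which we take as the origin.

\hd{2- Transitions:}
Let $K$ be the integer part of $|\log\e|^2$. We first glue loops for a single
engine, the motions $\Theta(t)$ and $r(t)$ of its neighbours being given:
\begin{equation}\label{pend}
\ddot\gamma+V\sin\gamma=\e\big(\sin(\Theta-\gamma)+\sin(r-\gamma)\big).
\end{equation}
Let $0<\tau_1<\dots<\tau_l<T$ be times with all gaps at least $K/2$, and put
$\Gamma_s(t)=-\pi+\sum_m(\gamma^0(t-\tau_m-s_m)+\pi)$.

\hd{Lemma 1:}
{\it Assume that $|r|,|v|\le\e^{1/2}$ and that, for each $m$,
$|\Theta(t)-\Theta^0(t-\tau_m)|\le\e^{1/2}(1+|t-\tau_m|)$ modulo $2\pi$. In a
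fixed $C^0$ neighbourhood of $\Gamma_0$, equation (\ref{pend}) has a unique
solution with $\gamma(0)=-\pi$ and $\gamma(T)=(2l-1)\pi+v$. It is
$C(\e+|v|)$-close in $C^1$ to some $\Gamma_s$ with $|s_m|\le C\e^{1/2}$. For every
weight $W>0$ with $|\dot W|\le W/4$, its variation with the data satisfies
$$\sup W|\delta\gamma|\le C\sup W(|\delta\Theta|+|\delta r|)+CW(T)|\delta v|.$$}

To prove this, impose $\gamma(\tau_m)=\gamma^0(-s_m)+2\pi(m-1)$, with $s$ small,
and solve on each interval separately. On a half-line, the decaying solutions of
the variational equation along the separatrix are the multiples of
$\dot\gamma^0$, which does not vanish. Hence the Dirichlet problems for
$\partial_t^2+V\cos\Gamma_s$ have Green functions $O(e^{-|t-t'|})$, uniformly in
the lengths of the intervals. Note that $e^{-K/8}\ll\e^2$. The implicit function
theorem gives on each interval a locally unique {\it loop}, $C(\e+|v|)$-close to
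$\Gamma_s$. It depends smoothly and uniformly on $s$, on $v$ and on the coupling
constant, and its own Green function is $O(e^{-|t-t'|/2})$.

The loops form a solution when the jumps $\Delta_m$ of $\dot\gamma$ at the times
$\tau_m$ vanish. Expand to first order in the coupling constant, at fixed $K$, and
integrate against $\dot\gamma^0(t-\tau_m-s_m)$. As
$\int\dot\gamma^0\sin\gamma^0=0$, we get
$$\e^{-1}\dot\gamma^0(-s_m)\Delta_m=-{\cal A}(s_m)+O(\e^{1/2})$$
in the $C^1$ sense with respect to $s_m$. The left side involves only the two
adjacent loops. Its derivative with respect to $s_{m\pm1}$, or to $v$, is
$O(\e^{-1}e^{-d/2})\le\e e^{-d/4}$, where $d$ is the length of the corresponding
interval. Its variation with $(\Theta,r)$ is at most
$C\int e^{-|t-\tau_m|/2}(|\delta\Theta|+|\delta r|)\,dt$. By Condition 1 the system
$\Delta_m=0$ is diagonally dominant, with or without the weights $W(\tau_m)$. The
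contraction principle solves it and gives the estimates. This proves Lemma 1.

\medskip
We now couple the engines to the chain. On a half-chain we use the norm
$$\|w\|=\sup_x\e^{-0.8x}(\dot w_x^2+V_xw_x^2)^{1/2}.$$
A {\it reference curve} is a $C^2$ curve $Q(t)$ in $\ell^2$, zero for $t\le2K$, such
that $|Q|_{\ell^2}+|\dot Q|_{\ell^2}\le\e$ and whose defect
$D=\NN(Q)-\ddot Q-HQ$ satisfies $|D_x|\le\e^{1+0.8x}$. With $w=u-Q$ and
$B=\NN'(Q)$ we have
\begin{equation}\label{weq}
\ddot w+Hw=F+Bw+D,
\end{equation}
$$F=\NN(Q+w)-\NN(Q)-Bw+\e\big(\sin(\gamma-u_1)+u_1\big)\delta_1.$$
Put $[F]=\e^{-1}\sum_x\Lambda^{x-1}|F_x|$. On the ball $\|w\|\le1$, the sum of the
first three terms of $F_x$ is $O(\e^{0.8}(|w_x|^2+\e|w_{x\pm1}|^2))$. In the norm
$[\,\cdot\,]$ this part has size and Lipschitz constant $O(\e)$. In particular
$[F]\le2$.

Let $t_N=(N+2)K$ and $I_N=[t_{N-1},t_N]$. We construct solutions $q^N$ of
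(\ref{chain}) on $[0,t_N]$, for $N\ge-2$. At $t=0$ the half-chains are at rest and
the clock has the initial data of $\Theta^0$. The engines are given by Lemma 1 with
$v=0$. A {\it tick} is a time at which the clock angle of $q^N$ lies in
$2\pi{\bf Z}$. At step $N$ we make a {\it decision} for each engine. Either it
waits, and we put $\chi_N=0$, or we add to its list $(\tau_m)$ a tick
$\tau\in I_N$, and we put $\chi_N=1$. The second choice is allowed if $N\ge0$ and
$\chi_{N-1}=0$. Let $W_N(t)=\exp(\frac14(t_{N-2}-t)_+)$, and extend $F^N$ by zero
after $t_N$.

\hd{Lemma 2:}
{\it Suppose that $\|w^M(t_M)\|\le1/2$ on both sides for all $M\le N$. Whatever
the decisions at step $N$, the solution $q^{N+1}$ exists. It satisfies
$\|w^{N+1}\|\le1$ on $[0,t_{N+1}]$, $\|w^{N+1}-w^N\|\le\e^{0.1}/W_N$ on $[0,t_N]$,
and
\begin{equation}\label{pulse}
\big[F^{N+1}-F^N-\e\chi_N\sin\gamma^0(t-\tau)\,\delta_1\big]\le C\e^{1/2}/W_N
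\quad\mbox{on }[0,t_{N+1}].
\end{equation}}

Let $Y$ be the state of the clock and of the two half-chains. With action-angle
variables $({\cal I},\varphi)$ for the clock, we measure differences by
$$|\delta Y|=\e^{-0.8}|\delta\varphi|+\e^{-0.85}|\delta{\cal I}|
+\|\delta u^{\rm left}\|+\|\delta u^{\rm right}\|.$$
When the engines are given, $Y$ solves a Cauchy problem, and
\begin{equation}\label{gron}
\tfrac d{dt}|\delta Y|\le C\e^{0.05}|\delta Y|+C\e^{0.15}|\delta\gamma|.
\end{equation}
Continue $q^N$ to $[0,t_{N+1}]$ by freezing the engines and solving for $Y$. Call
the result $(\bar\gamma,\bar Y)$. On the added interval, $\|w\|$ changes by
$O(K\e^{0.2})$ and ${\cal I}$ by $O(K\e)$. We look for $Y^{N+1}$ in the ball
$\sup W_N|Y-\bar Y|\le\e^{0.1}$, the earlier solutions having been found in the
analogous balls.

Since $\sum_{M:\,t_{M+1}\ge t}1/W_M(t)\le C$, all the corrections made at a given
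time add up to $O(\e^{0.1})$. So throughout the ball $\|w\|\le1/2+C\e^{0.1}$, and
the clock angle at each $\tau_m$ is $O(\e^{0.9})$ modulo $2\pi$. Along $q^N$ the
total energy is conserved, the engines have the separatrix energy up to $O(\e)$,
and the half-chains and couplings carry an energy $O(\e)$. Thus ${\cal I}$ stays
within $O(K\e)$ of its initial value along $\bar Y$. It follows that Lemma 1
applies, with the new lists, to every $Y$ in the ball. It also follows that
consecutive ticks are less than $2h$ apart.

Let $\gamma(Y)$ be the solution given by Lemma 1. Put $T=t_N$ if $\chi_N=0$, and
$T=t_{N-1}-K/2$ otherwise. On $[0,T]$ the curves $\gamma(\bar Y)$ and $\bar\gamma$
solve the same problem, with values of $v$ that are $O(\e)$. After $T$ we know both
curves up to $O(\e^{1/2})$. The weighted estimate of Lemma 1 therefore gives
$$\gamma(Y)-\bar\gamma=\chi_N\big(\gamma^0(t-\tau)+\pi\big)+O(\e^{1/2}/W_N).$$
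Now send $Y$ to the solution of the Cauchy problem driven by $\gamma(Y)$. By
(\ref{gron}) this map is a contraction, with values within $CK\e^{0.15}$ of
$\bar Y$. Its fixed point is $q^{N+1}$. Estimate (\ref{pulse}) follows from the
last display and the Lipschitz bound on $F$. This proves Lemma 2.

\hd{Proposition:}
{\it There is an absolute constant $p_1$ for which the following holds. The
reference curves and the decisions can be chosen so that $\|w^N(t_N)\|\le1/2$ on
both sides for all $N$, and so that, for infinitely many $k$,
$|Q_k(t)|\ge k^{-p_1-2}$ at some time $t\in[k,\e^{-2k}]$.}

\medskip
This implies the theorem. The corrections in Lemma 2 are summable on bounded
intervals, so $q^N$ converges to a solution on $[0,\infty)$. Its half-chains start
at rest, and $|u_k-Q_k|\le\e^{0.8k}$ at all times. We may take $p_0=2p_1+5$.

\hd{3- Proof of the proposition:}
The decisions of one engine enter the estimate (\ref{pulse}) of the other side only
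through its error term. So we may deal with one side. Put
$$c_j=\langle\phi_j,\dot w+i\nu_jw\rangle,\qquad z_j=\frac{c_j}{\e\phi_j(1)},\qquad
\FF(\nu,t)=\e^{-1}\sum_xP_x(\nu)F_x(t),$$
where the bracket is bilinear. For $\nu\in[\frac12,2]$ let
$\sigma_N(\nu)=\int e^{-i\nu t}(\FF^{N+1}-\FF^N)(\nu,t)\,dt$. By (\ref{weq}),
\begin{equation}\label{duh}
e^{-i\nu_jt_N}z_j^N(t_N)=\sum_{M<N}\sigma_M(\nu_j)
+\int_0^{t_N}e^{-i\nu_jt}\,\frac{\langle\phi_j,Bw^N+D\rangle}{\e\phi_j(1)}\,dt.
\end{equation}
We can afford bounds on $z_j$ that grow exponentially with $j$. Indeed, Condition 2
and (\ref{count}) give
\begin{equation}\label{rec}
|z_j|\le\e^{-0.1(1+d_j)}\mbox{ for all }j\quad\Longrightarrow\quad
\sum_j|c_j\phi_j(x)|\le C\e^{0.9}\kappa^{0.89(x-1)}\le C\e^{0.1+0.8x}.
\end{equation}

Fix a cutoff of Gevrey order $3/2$, equal to $1$ on $[\frac12,2]$ and supported in
$[\frac14,\frac52]$. Its product with a function holomorphic near the support is
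the Fourier transform of a kernel $O(e^{-c|t|^{2/3}})$. For $P_x$ the constant is
$C\Lambda^{x-1}$, by Cauchy's estimates. Hence (\ref{pulse}) shows that
$\sigma_N(\nu)=\int e^{-i\nu t}\mu_N(dt)$, for a complex measure $\mu_N$ with
\begin{equation}\label{meas}
\int e^{2\sqrt{|t-t_N|/K}}\,\big|\mu_N(dt)-\chi_N\sin\gamma^0(t-\tau)\,dt\big|
\le CK\e^{1/2}.
\end{equation}

\medskip\noindent{\it A filter.}
We will be able to make long averages small, whereas (\ref{duh}) requires bounded
sums. To pass from the first to the second we use the triangular coordinates of
the theory of bounded controls \cite{Teel,SSY}. Let $J$ be a power of $2$, let
$g_j=K^{-90j}$, and define
$$(A\xi)_j=i\nu_j\xi_j+\sum_{l<j}g_l\xi_l,\qquad\xi\in{\bf C}^J.$$
At step $N$ the auxiliary vector $\xi$ jumps at time $t_N$ by
$\int e^{A(t_N-s)}{\bf1}\,\mu_N(ds)$, where ${\bf1}=(1,\dots,1)$. It then follows
$\dot\xi=A\xi$ until $t_{N+1}$. The components of $e^{At}{\bf1}$ are bounded by
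$\prod(1+g_l|t|)\le e^{\frac12\sqrt{|t|/K}}$, so those of the jump are bounded by
$C$. Put
\begin{equation}\label{edef}
e_N(\nu)=\sigma_N(\nu)
+\int\mu_N(ds)\int_s^{t_N}e^{-i\nu t}\,g\cdot e^{A(t-s)}{\bf1}\,dt
+\int_{t_N}^{t_{N+1}}e^{-i\nu t}\,g\cdot\xi(t)\,dt.
\end{equation}
If a last component $\xi_\nu$, of frequency $\nu$, is appended to $\xi$, then
$e_N(\nu)$ is the increment of $e^{-i\nu t}\xi_\nu$ during the step. Set
$$S_j(\nu)=\prod_{l<j}\frac{i(\nu-\nu_l)}{i(\nu-\nu_l)+g_l},\qquad S=S_{J+1}.$$
The form $S\xi_\nu+\sum_l(S_l-S_{l+1})\xi_l$ is a left eigenvector of the extended
matrix, with eigenvalue $i\nu$. Its coefficients have modulus at most $1$ and sum
$1$. So, over any range of consecutive steps,
\begin{equation}\label{filter}
\Big|\sum\sigma_N(\nu)-S(\nu)\sum e_N(\nu)\Big|\le2\sup\sum_l|\xi_l|.
\end{equation}
For $\nu=\nu_j$ with $j\le J$ we have $S(\nu)=0$, and only the components $l\le j$
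occur. In that case (\ref{filter}) remains true if $J$ is increased along the way.
New components of $\xi$ always start from zero. We shall maintain the bound
\begin{equation}\label{xib}
Kg_j|\xi_j|\le K^{-j}.
\end{equation}
If it holds at the beginning of step $N$, it holds up to a factor $2$ during the
step. Then $e_N-\sigma_N$ is the transform of a measure whose mass, with the weight
$e^{\sqrt{|t-t_N|/K}}$, is at most $C/K$.

\medskip\noindent{\it Choice of the decisions.}
A {\it test} is a finite sum $f(t)=\sum f_\nu e^{-i\nu t}$ with
$\nu\in[\frac12,2]$. We write $\langle e,f\rangle=\Re\sum f_\nu e(\nu)$, and
$$\tilde f(\tau)=\Re\int f(t)\sin\gamma^0(t-\tau)\,dt,\qquad
G_N=\max_{I_N}(-\tilde f)_+,\qquad
|f|_N=\sum_{r\in{\bf Z}}e^{-\sqrt{|r|}}G_{N+r}.$$
The functional $|f|_N$ is sublinear and at most $C\|f\|_\infty$. We claim that
\begin{equation}\label{env}
|f|+|\tilde f'|\le C|f|_N\quad\mbox{on }I_N,
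\end{equation}
with $C$ independent of $h$. The transform of $\sin\gamma^0$ is a multiple of
$\nu/\cosh(\pi\nu/2\sqrt V)$, which has no zero on the support of the cutoff. So
$f$ and $\tilde f'$ are convolutions of $\tilde f$ with kernels
$O(e^{-c|t|^{2/3}})$. Take $\rho=|\rho_0|^2*e^{-3\sqrt{|t|}}$, where the transform
of $\rho_0$ is a Gevrey bump supported in $[-\frac18,\frac18]$. Then $\rho$ is
comparable to $e^{-3\sqrt{|t|}}$, and $\rho*\tilde f=0$. Therefore
$\rho*|\tilde f|=2\rho*(-\tilde f)_+\le C|f|_N$ on $I_N$, which gives (\ref{env}).

Let $\eta_\ell=K^{-2^{\ell+2}}$, $T_{-1}=1$ and
$T_\ell=\eta_\ell^{-5}T_{\ell-1}\le K^{40\cdot2^\ell}$. A {\it block of level
$\ell$} consists of $T_\ell$ consecutive steps, and is divided into blocks of level
$\ell-1$. The next lemma is a multiscale form of Blackwell's approachability
argument \cite{Bla}, with Lagrange multipliers updated as in \cite{Nee}. It applies
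as long as (\ref{xib}) and the hypothesis of Lemma 2 hold.

\hd{Lemma 3:}
{\it There are functionals $\Phi_N$, depending only on earlier decisions, with
$|\Phi_N(f)|\le C\|f\|_\infty$ and the following property. Let $[N_0,N_1)$ be a
block of level $\ell\ge0$, and let $f$ be a test. The decisions in the block can be
made one after the other so that
\begin{equation}\label{gain}
\sum_{N_0\le N<N_1}\big(\langle e_N,f\rangle+\eta_\ell^2|f|_N\big)
\le\Phi_{N_0}(f)-\Phi_{N_1}(f),
\end{equation}
and so that, on each completed block of level $0\le\ell'\le\ell$ inside it,
\begin{equation}\label{cal}
\Big|\sum e_N(\nu_j)\Big|\le K^{-2j}T_{\ell'}\qquad\mbox{for }j\le2^{\ell'}.
\end{equation}}

We begin with a single step. By (\ref{meas}) and (\ref{env}), any decision gives
$\langle e_N,f\rangle=\chi_N\tilde f(\tau)+O(|f|_N/K)$. In particular
$|\langle e_N,f\rangle|\le C|f|_N$. Take $\chi_N=1$ exactly when $\chi_{N-1}=0$ and
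$G_N>G_{N+1}/2$, and let $\tau$ be the tick of $I_N$ nearest to a minimum point of
$\tilde f$ on $I_N$. Then
$$\langle e_N,f\rangle\le-\chi_NG_N+C(h+1/K)|f|_N,$$
and an inspection of the three cases gives
$$-\chi_NG_N\le-\tfrac13G_N+\tfrac16G_{N+1}
+\tfrac13(\chi_{N-1}G_N-\chi_NG_{N+1}).$$
Define $c_0$ by $2c_0\sum_re^{-\sqrt{|r|}}=1/6$, and fix $h_0$ so that
$C(h_0+1/K)\le c_0$ for small $\e$. Write
$2c_0|f|_N-\frac13G_N+\frac16G_{N+1}=\sum_r\alpha_rG_{N+r}$, so that
$\sum\alpha_r=0$, and put
$$\Phi_N(f)=\tfrac13\chi_{N-1}G_N+\sum_r\Big(\sum_{r'\le r}\alpha_{r'}\Big)G_{N+r}.$$
We obtain $\langle e_N,f\rangle+c_0|f|_N\le\Phi_N(f)-\Phi_{N+1}(f)$. This is
(\ref{gain}) at level $-1$, with the constant $c_0$. Moreover $\Phi_N$ is
$C$-Lipschitz for $\|\cdot\|_\infty$, and $|\Phi_N(f)-\Phi_{N+1}(f)|\le C|f|_N$ for
all decisions.

We pass from level $\ell-1$ to level $\ell$. Write $\eta=\eta_\ell$, $M=\eta^{-5}$,
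$T=T_{\ell-1}$ and $L=\sum|f|_N$. We may assume $L>0$. Otherwise $f=0$,
(\ref{gain}) is trivial, and we play with any other test. In the $m$-th sub-block,
$0\le m<M$, we apply the induction hypothesis to the test
$$f_m=f+b\,2^{-\ell/2}\sum_{j\le2^\ell}\bar s_{m,j}\,e^{-i\nu_jt},$$
where $b>0$ is chosen below. The vectors $s_m$ are defined by $s_0=0$ and
$$s_{m+1}=s_m+v_m-\eta T\frac{s_m}{|s_m|},\qquad
v_{m,j}=2^{-\ell/2}\sum_{\mbox{\scriptsize sub-block }m}e_N(\nu_j),$$
with the convention $0/0=0$. We have $|v_m|\le CT$, and hence
$$\Re\bar s_m\cdot v_m\ge\tfrac12\big(|s_{m+1}|^2-|s_m|^2\big)+\eta T|s_m|-CT^2.$$
In (\ref{gain}) at level $\ell-1$, lower the constant to $2\eta^2$ and use
$|f_m|_N\ge|f|_N-Cb|s_m|$. The resulting loss is absorbed by the term
$b\eta T|s_m|$. When we sum over $m$, the terms $\Phi$ telescope up to an error
$CbMT$. Thus
$$\sum\langle e_N,f\rangle+2\eta^2L+\tfrac b2|s_M|^2
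\le\Phi_{N_0}(f)-\Phi_{N_1}(f)+C_1bMT^2.$$
The choice $b=\eta^2L/(C_1MT^2)$ gives (\ref{gain}). It also gives
$b|s_M|^2\le CL$, so $|s_M|\le\eta MT$. Therefore $|\sum v_m|\le2\eta T_\ell$, which
implies (\ref{cal}). This proves Lemma 3.

\hd{Lemma 4:}
{\it If (\ref{cal}) holds on all completed blocks with $2^{\ell'}\le J$, then
(\ref{xib}) persists. In particular $\sum_{l\le j}|\xi_l|\le K^{90j}$.}

\medskip
The increment of $X=e^{-i\nu_jt}\xi_j$ is given by (\ref{edef}), with $\nu=\nu_j$
and with $g_l$ replaced by $0$ for $l\ge j$. While (\ref{xib}) holds, it equals
$e_N(\nu_j)-g_j\int X\,dt+O(K^{-j-1})$. Let $2^{\ell-1}<j\le2^\ell$, and put
$\alpha=Kg_jT_\ell\le K^{1-10j}$. Inside a block of level $\ell$, $X$ varies by at
most $CT_\ell$. Across such a block, (\ref{cal}) gives
$$|X_{\rm end}|\le(1-\alpha)|X_{\rm start}|+CK^{-j-1}T_\ell.$$
So $Kg_j|X|\le CK^{-j-1}+C\alpha<K^{-j}$ at all times, and Lemma 4 is proved.

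\medskip\noindent{\it A distant periodic orbit.}
Let $k$ be large, depending on $\e$ and on the disorder. Let $\Pi$ be the
projection on the modes with $d_j\le30k$, and $\Pi^\perp=1-\Pi$. The modes with
$d_j>2k$ contribute little to $\sum_j\phi_j(k)^2=1$, and there are $O(k)$ others.
So some mode, denoted by $*$, has $d_*\le2k$ and $|\phi_*(k)|\ge1/k$. Put
$r_j=\sum_x\e^{1.1|x-k|}|\phi_j(x)|$. By Condition 2,
\begin{equation}\label{rj}
|\phi_*(x)|\le Ck^3\kappa^{|x-k|},\qquad
\sum_jr_j|\phi_j(x)|\le Ck^2\kappa^{|x-k|}.
\end{equation}
From $|\phi_j(x)|\le(\lambda^x\e^{d_j})^{1/2}$ and (\ref{count}) we also get
\begin{equation}\label{far}
|u_x|\le\e^{0.89|x-k|}\mbox{ for all }x\quad\Longrightarrow\quad
|\Pi^\perp u|_{\ell^2}\le\e^{13k}.
\end{equation}

\hd{Lemma 5:}
{\it Let $p_1$ be a large absolute constant. Let $a(t)\in[0,k^{-p_1}]$ be smooth
and zero for $t\le2K$, with $|\dot a|+|\ddot a|\le Ck^{-p_1}\e^{1.2k}$. There is a
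reference curve $Q$, vanishing with $a$, such that:

{\rm(a)} $Q_k=a\phi_*(k)(\cos\theta+O(1/k))$, where $|\dot\theta-\nu_*|\le k^{-500}$.
Moreover $\Pi^\perp D=\Pi^\perp\NN(Q)$, and
$$|B_{xy}|+|\NN(Q)_x|\le\kappa^{2|x-k|},\qquad|(\Pi D)_x|\le\e^{1.2k}\kappa^{|x-k|}.$$

{\rm(b)} For $d_j\le30k$ there is a time dependent linear form $Z_j$ in
$(w,\dot w)$, equal to $z_j$ when $a=0$. Along the solutions of (\ref{weq}) with
$\|w\|\le1$, it satisfies
\begin{equation}\label{Zeq}
\dot Z_j=i\nu_jZ_j+\beta_j\FF(\nu_j,t)+\beta_j'e^{2i\theta}\FF(2\nu_*-\nu_j,t)
+O\big(k^{-500}(1+|Z_j|)\big),
\end{equation}
\begin{equation}\label{cZ}
|c_j|\le2\e\phi_j(1)|Z_j|+k^{-500}r_j\e^{0.8k}(1+|Z_j|).
\end{equation}
Here $|\beta_j|+|\beta_j'|=1$, $|\dot\beta_j|+|\dot\beta_j'|\le k^{-500}$ and
$\beta_*'=0$.}

\medskip
We first take $a$ constant and complex, with $|a|\le k^{-C}$, and we write $\delta$
for any quantity bounded by $|a|k^C$. Constants depending on $\e$ are absorbed in a
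factor $k$. For $u=\sum u^me^{im\theta}$ put
$|u|_\alpha=\sum_m\sup_x\e^{-\alpha|x-k|}|u^m_x|$. By Condition 2, a function of
$H$ bounded by $1$ maps $|\cdot|_{\alpha'}$ to $|\cdot|_\alpha$ with norm $O(k^2)$,
if $\alpha<\alpha'$ and $\alpha\le0.999$.

We solve $\omega^2Q_{\theta\theta}+HQ=\Pi\NN(Q)$ in the range of $\Pi$. We take
$Q=a\phi_*\cos\theta+Q'$, where $Q'$ is even in $\theta$, has odd harmonics only,
and is orthogonal to $\phi_*\cos\theta$. The component along $\phi_*\cos\theta$
determines $\omega$. By Condition 3, the other divisors $\nu_l^2-m^2\omega^2$ have
modulus at least $ck^{-15}m^2$. Since $\NN$ is cubic, the contraction principle
gives a solution, analytic in $a$ and real for real $a$, with
$|Q'_{\theta\theta}|_{0.999}\le\delta|a|$ and $|\omega-\nu_*|\le\delta$. The matrix
$B$ is symmetric and tridiagonal. It has even harmonics only, and size
$\delta\kappa^{2|x-k|}$.

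Let $j\ne*$. We look for a solution $\zeta=e^{-i\mu t}\psi(\theta)$ of
$\ddot\zeta+H\zeta=\Pi B\zeta$, where $\dot\theta=\omega$. This means
\begin{equation}\label{floq}
\big(H-(\mu-m\omega)^2\big)\psi^m=\Pi(B\psi)^m\quad(m\mbox{ even}),
\qquad\langle\phi_j,\psi^0\rangle=1.
\end{equation}
The component $(j,0)$ determines $\mu$. The other divisors with $m=0,2$ are bounded
below by Condition 3. For the remaining $m$ we have $|\mu-m\omega|\ge2.58$. As
$|B\phi_j|_{0.89}\le\delta r_j$, the contraction principle gives
$\psi=\phi_j+\psi'$ in the range of $\Pi$, analytic in $a$, with
$$|\psi'|_{0.85}+|\psi'_\theta|_{0.85}\le\delta r_j,\qquad|\mu-\nu_j|\le\delta.$$

The main point is to compare $\psi$ with its exponentially small value at $x=1$. Let
${\cal M}=\sup_x\lambda^{-x}|\psi^0_x|>0$. The definition of $r_j$ gives
$r_j\le C{\cal M}\lambda^k+\delta r_j$. So $\psi_x$ has size at most
$C{\cal M}\lambda^{\max(x,k)}$. Using $\kappa^2\lambda<1$ and (\ref{far}), we get
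\begin{equation}\label{src}
\sum_m|\Pi^\perp(B\psi)^m|_{\ell^2}\le\delta{\cal M},\qquad
\sum_m\sup_x\lambda^{-x}\big|(\Pi B\psi)^m_x\big|\le\delta{\cal M}.
\end{equation}
Now solve (\ref{floq}) for $m=0$ as a recursion from $x=1$. Its growth per step is
at most $1.1/\e=0.55\lambda$. Hence
${\cal M}\le|\psi_1^0|/\lambda+\delta{\cal M}$, and ${\cal M}\le|\psi^0_1|$. In
particular $\psi^0_1$ does not vanish on the disc of values of $a$. The function
$\log(2/\psi^0_1)$ has positive real part, of order $k|\log\e|$ at $a=0$. The
Borel--Carath\'eodory inequality therefore gives $\psi^0_1=\phi_j(1)(1+\delta)$.

For $m=2$ we use the same recursion, whose growth per step is at most $\Lambda$.
For $m\ne0,2$, the diagonal of the operator in (\ref{floq}) has modulus at least
$\max(4.5,cm^2)$. Its off-diagonal part has norm at most $2.1$ for the weight
$\lambda^{-x}$. So these harmonics add up to $O(\delta{\cal M}\lambda^x)$, even
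after one derivative in $\theta$. With $m_j=\phi_j(1)+|\psi^2_1|$, we conclude that
\begin{equation}\label{shape}
\psi_x=\phi_j(1)P_x(\nu_j)+\psi^2_1e^{2i\theta}P_x(2\nu_*-\nu_j)
+O(\delta m_j\Lambda^x).
\end{equation}

Put $b_j=\sum_me^{im\theta}\langle\psi^m,\dot w+i(\mu-m\omega)w\rangle$. For
$\|w\|\le1$ we have
\begin{equation}\label{bc}
|b_j-c_j|\le\delta|c_j|+\delta r_j\e^{0.8k}.
\end{equation}
Up to the factor $e^{i\mu t}$, $b_j$ is the Wronskian of $\zeta$ and $w$. Thus
\begin{equation}\label{beq}
\dot b_j=i\nu_jb_j+O(\delta|b_j|)+\langle\psi,F+\Pi D\rangle
+\langle\Pi^\perp B\psi,w\rangle.
\end{equation}

For $j=*$ we use the two solutions $a^{-1}Q_\theta$ and $Q_a+t\omega_aQ_\theta$ of
the linearized equation. We take $\psi=e^{i\theta}(Q_a+ia^{-1}Q_\theta)$ and
$$b_*=\langle\psi,\dot w\rangle-e^{i\theta}
\big\langle(\omega Q_\theta)_a+ia^{-1}\omega Q_{\theta\theta},w\big\rangle.$$
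Then (\ref{bc}) holds because $r_*\ge1/k$, and (\ref{beq}) holds for real $a$
because $|a\omega_a|\le\delta$. The function $2Q/a$ solves a system like
(\ref{floq}), with $B$ replaced by $\int_0^1\NN'(sQ)\,ds$. Its harmonics $\pm1$ play
the part of $m=0$, and the others have frequencies above $2.58$. The argument above
gives
$$Q_x=a\phi_*(1)\big(P_x(\nu_*)\cos\theta+O(\delta\Lambda^x)\big).$$
This may be differentiated in $\theta$, and also in $a$ by Cauchy's estimates. So
(\ref{shape}) holds for $j=*$, without its second term and with $m_*=\phi_*(1)$. By
(\ref{far}), $|\Pi^\perp B\psi|_{\ell^2}\le\delta m_*$.

Finally let $a=a(t)$ and $\dot\theta=\omega(a(t))$. For $p_1$ large we get (a), the
term $\Pi D$ coming from $\dot a$ and $\ddot a$. We also have
$|(\Pi^\perp\NN(Q))_x|\le\min(\e^{13k},\kappa^{|x-k|})$, so $Q$ is a reference
curve. Put
$$Z_j=b_j/(\e m_j),\qquad\beta_j=\phi_j(1)/m_j,\qquad
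\beta_j'=\psi^2_1/m_j\quad(j\ne*).$$
Then (\ref{cZ}) follows from (\ref{bc}) and $|\psi^2_1|\le\delta r_j\e^{0.85k}$.

To get (\ref{Zeq}), insert (\ref{shape}) in $\langle\psi,F\rangle$. Three errors
remain. The last term of (\ref{beq}) is at most $\delta m_j$. The variation of $a$
adds $|\dot a|k^C(|c_j|+r_j)$ to $\dot b_j$, and $|\dot a|k^Cr_j$ to the derivative
of $\psi_1^2$; both are negligible since $r_j\le Cm_j\lambda^k$. Lastly,
$|\psi_x|\le C\min(1,m_j\Lambda^x)$ and $m_j\ge\e^{30k}$. Splitting the sum at
$x=32k$ gives $|\langle\psi,\Pi D\rangle|\le m_j\e^{0.1k}$. This proves Lemma 5.

\medskip\noindent{\it Conclusion.}
The construction is a succession of {\it stages}. In each of them one periodic
orbit is switched on and then off. We write $z_j$ for $z_j^N(t_N)$, and put
$R_j=\e^{-0.09(1+d_j)}$. At the beginning of a stage we assume that the modes not
yet in the filter satisfy $|z_j|\le R_j$ and $\sup_j|z_j|<\infty$. This is true at
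$N=0$, where the filter is empty and $|z_j|\le4K$.

Choose $k$ much larger than this supremum, than the present time and than the
previous value of $k$. Enlarge the filter to the least $J=2^\ell$ with $K^J\ge k$;
then $K^J\le k^2$. Let $T\in[k^{220},2k^{220}]$ be a multiple of $T_\ell$, and call
$T$ consecutive steps a {\it round}. The stage consists of a whole number of rounds
and lasts between $\e^{-1.2k}$ and $2\e^{-1.2k}$. We take $a=0$ during the first and
last rounds, and $a=k^{-p_1}$ during the middle third of the stage. By Lemma 5(a),
$|Q_k|$ reaches $k^{-p_1-2}$ at a time in $[k,\e^{-2k}]$.

Each block of level $\ell$ is played according to Lemma 3, with a test that is
fixed during each round and specified below. By Lemma 4, (\ref{xib}) is maintained.
It remains to check that $\|w^N(t_N)\|\le1/2$. We argue by induction on $N$, so
Lemma 2 provides $\|w^N\|\le1$ on $[0,t_N]$.

Note first that a finished stage, with parameter $k'$, ended with a round in which
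$Q=0$. By Lemmas 2 and 5(a), all later corrections change its contribution to the
integral in (\ref{duh}) by less than $2^{-k'}$, uniformly in $j$. We now
distinguish three kinds of modes.

{\it Near modes, $j\le J$.} Here $d_j\le3J=O(\log k)$. From
$|\phi_j(x)|\le C\kappa^{x-1}\e^{-d_j}$ and Lemma 5(a) we get
$|\langle\phi_j,Bw+D\rangle|\le\e^{1.75k}$. So the present stage contributes at most
$\e^{k/2}$ to the integral in (\ref{duh}). Apply (\ref{filter}) from the step at
which the mode entered the filter. With (\ref{count}) this gives
$$|z_j|\le R_j+2K^{90j}+2\le\e^{-0.1(1+d_j)}.$$

{\it Far modes, $d_j>30k$.} By Lemma 5(a) the integrand in (\ref{duh}) is at most
$C\lambda^k$, and $|\sigma_N|\le C$. Hence $|z_j|\le\e^{-2.3k}\le R_j$ during the
whole stage.

{\it Intermediate modes.} There are $O(k)$ of them, and $*$ is one. Let $X^N$ be the
vector with components $e^{-i\nu_jt_N}Z_j^N(t_N)$, with the Euclidean norm. We claim
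that $|X^N|\le k^{257}$. In the first round any test will do, since (\ref{duh})
gives $|X^N|\le k^{222}$.

Consider a later round, beginning at step $N_0$. Put $X=X^{N_0}$ and
$\nu_j'=2\nu_*-\nu_j$. Integrate (\ref{Zeq}) for $q^N$ and for $q^{N_0}$ from the
time $t_{N_0}-k^2$. Up to that time the two solutions, and their forcings, differ by
$O(e^{-k^2/5})$ with exponential decay in the past. This is negligible, since
$m_j\ge\e^{30k}$. The interval of integration is shorter than $k^{221}$, and
$|Z_j|\le k^{258}$ on it by Gronwall's lemma. We may therefore freeze $\beta_j$ and
$\beta_j''=\beta_j'e^{2i(\theta-\nu_*t)}$. Since $\FF$ is real, we obtain
\begin{equation}\label{incr}
X^N_j-X_j=\sum_{N_0\le M<N}
\Big(\beta_j\sigma_M(\nu_j)+\beta_j''\,\overline{\sigma_M(\nu_j')}\Big)+O(1/k).
\end{equation}
In particular $|X^N-X|\le kT$ during the round.

The frequencies $\nu_j$ and $\nu'_j$ (the latter for $j\ne*$) lie in
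$[\frac12,2]$. By Condition 3 they are $k^{-15}$-separated from one another and from
$\nu_1,\dots,\nu_J$. The same condition, with $J$ in place of $k$, shows that each
of them is at distance at least $J^{-15}/2$ from all but one of
$\nu_1,\dots,\nu_J$. So at these frequencies
$$|S(\nu)|^{-1}\le(1+k^{15})\prod_l(1+2J^{15}g_l)\le k^{16}.$$
For this round we choose the test
$$f(t)=\sum_j\Big(\bar X_j\beta_jS(\nu_j)e^{-i\nu_jt}
+X_j\overline{\beta_j''}\,S(\nu_j')e^{-i\nu_j't}\Big).$$
Its largest coefficient has modulus at least $k^{-17}|X|$. Integrate $f$ against the
corresponding exponential and use (\ref{env}). This gives
$\sum|f|_M\ge ck^{-17}T|X|$, the sum being over the round. We also have
$\eta_\ell^2=K^{-8J}\ge k^{-16}$ and $K^{90J}\le k^{180}$. Let $X'$ be the vector at
the end of the round. From (\ref{incr}), (\ref{filter}) and (\ref{gain}),
$$\Re\bar X\cdot(X'-X)\le\sum\langle e_M,f\rangle+k^{182}|X|\le-k^{-34}T|X|.$$
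Therefore
$$|X'|^2\le|X|^2-k^{-34}T|X|+k^2T^2.$$
So the norm does not increase over a round that begins with $|X|\ge k^{36}T$. As it
never varies by more than $kT$ within a round, the claim follows.

For an intermediate mode, $k\le K^J\le K^{4(1+d_j)}$, hence $2k^{257}\le R_j$. We
apply (\ref{rec}) to the near modes, to the far modes, and to the first term of
(\ref{cZ}). By (\ref{rj}), the second term of (\ref{cZ}) contributes
$O(k^{-240})$ to $\|w\|$. Thus $\|w^N(t_N)\|\le C\e^{0.1}\le1/2$, which closes the
induction on $N$.

At the end of the stage $a=0$, so $Z_j=z_j$. The modes outside the filter then
satisfy $|z_j|\le\min(R_j,\e^{-2.3k})$, and the next stage can begin. The
proposition is proved.

\begin{small}
\begin{thebibliography}{99}
\bibitem{Aiz} M. Aizenman, Localization at weak disorder: some elementary bounds,
{\it Rev. Math. Phys.} 6 (1994).
\bibitem{AW} M. Aizenman, S. Warzel, {\it Random Operators}, Grad. Stud. Math. 168,
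AMS, 2015.
\bibitem{AF} C. Albanese, J. Fr\"ohlich, Perturbation theory for periodic orbits in
a class of infinite dimensional Hamiltonian systems, {\it Comm. Math. Phys.} 138
(1991).
\bibitem{Arn} V. I. Arnold, Instability of dynamical systems with several degrees
of freedom, {\it Soviet Math. Dokl.} 5 (1964).
\bibitem{BFG} G. Benettin, J. Fr\"ohlich, A. Giorgilli, A Nekhoroshev-type theorem
for Hamiltonian systems with infinitely many degrees of freedom, {\it Comm. Math.
Phys.} 119 (1988).
\bibitem{Ber} P. Bernard, Perturbation d'un hamiltonien partiellement hyperbolique,
{\it C. R. Acad. Sci. Paris S\'er. I} 323 (1996).
\bibitem{Bes} U. Bessi, An approach to Arnold's diffusion through the calculus of
variations, {\it Nonlinear Anal.} 26 (1996).
\bibitem{Bla} D. Blackwell, An analog of the minimax theorem for vector payoffs,
{\it Pacific J. Math.} 6 (1956).
\bibitem{BW} J. Bourgain, W.-M. Wang, Quasi-periodic solutions of nonlinear random
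Schr\"odinger equations, {\it J. Eur. Math. Soc.} 10 (2008).
\bibitem{DHP} W. De Roeck, F. Huveneers, O. Pro\'sniak, Long persistence of
localization in a disordered anharmonic chain beyond the atomic limit, preprint
(2023).
\bibitem{Rev} S. Fishman, Y. Krivolapov, A. Soffer, The nonlinear Schr\"odinger
equation with a random potential: results and puzzles, {\it Nonlinearity} 25 (2012).
\bibitem{FKS} S. Flach, D. Krimer, Ch. Skokos, Universal spreading of wave packets
in disordered nonlinear systems, {\it Phys. Rev. Lett.} 102 (2009).
\bibitem{FSW} J. Fr\"ohlich, T. Spencer, C. E. Wayne, Localization in disordered,
nonlinear dynamical systems, {\it J. Stat. Phys.} 42 (1986).
\bibitem{GT} V. Gelfreich, D. Turaev, Unbounded energy growth in Hamiltonian systems
with a slowly varying parameter, {\it Comm. Math. Phys.} 283 (2008).
\bibitem{GG} F. Giuliani, M. Guardia, Arnold diffusion in Hamiltonian systems on
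infinite lattices, {\it Comm. Pure Appl. Math.} 77 (2024).
\bibitem{KLS} V. Kaloshin, M. Levi, M. Saprykina, Arnol'd diffusion in a pendulum
lattice, {\it Comm. Pure Appl. Math.} 67 (2014).
\bibitem{Min} N. Minami, Local fluctuation of the spectrum of a multidimensional
Anderson tight binding model, {\it Comm. Math. Phys.} 177 (1996).
\bibitem{Nee} M. Neely, {\it Stochastic Network Optimization with Application to
Communication and Queueing Systems}, Morgan and Claypool, 2010.
\bibitem{PS} A. Pikovsky, D. Shepelyansky, Destruction of Anderson localization by a
weak nonlinearity, {\it Phys. Rev. Lett.} 100 (2008).
\bibitem{SSY} H. Sussmann, E. Sontag, Y. Yang, A general result on the stabilization
of linear systems using bounded controls, {\it IEEE Trans. Automat. Control} 39
(1994).
\bibitem{Teel} A. Teel, Global stabilization and restricted tracking for multiple
integrators with bounded controls, {\it Systems Control Lett.} 18 (1992).
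\bibitem{WZ} W.-M. Wang, Z. Zhang, Long time Anderson localization for the nonlinear
random Schr\"odinger equation, {\it J. Stat. Phys.} 134 (2009).
\end{thebibliography}
\end{small}

\end{document}
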